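\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\V}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{On trapping of linear water waves by convex bodies in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider time-harmonic waves in deep water around a fixed three-dimensional obstacle. We prove that there are no trapped modes, at any frequency, if the obstacle cuts the water surface in a disc and lies inside the $45^\circ$ cone through the waterline, or if it is submerged inside a $45^\circ$ cone with vertex on the surface. This is a three-dimensional version of the theorem of Simon and Ursell.

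We then show that the angle is sharp for surface-piercing bodies, and that convexity does not imply uniqueness. There exist smooth convex bodies, both surface-piercing and totally submerged, which support trapped modes. In particular, a partially immersed ball can be made to trap waves by an arbitrarily small smooth deformation preserving its waterline if and only if the depth of its centre is at least $1/\sqrt2$ times its radius.
\end{abstract}

\maketitle

\section{Introduction.}

We consider waves of small amplitude in infinitely deep water containing a fixed rigid obstacle. Points are written as $X=(x,y)$, where $x\in\mathbb R^2$ has polar coordinates $(r,\theta)$ and the $y$-axis points upwards. The obstacle is a compact set $B\subset\{y\le0\}$, and the water domain $\Omega=\{y<0\}\setminus B$ is assumed connected. We denote by $F=\{y=0\}\setminus B$ the free surface, by $S$ the wetted surface, and by $N$ the normal pointing out of $\Omega$. The homogeneous problem is
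\begin{equation}\label{P}
\Delta u=0\ \text{ in }\Omega,\qquad \partial_Nu=0\ \text{ on }S,\qquad \partial_yu=\nu u\ \text{ on }F,
\end{equation}
where $\nu>0$. Let $\V$ be the energy space, with $\|u\|_\V^2=\int_\Omega|\nabla u|^2+\int_Fu^2$; it is enough to consider real functions. A \emph{trapped mode} is a non-zero $u\in\V$ such that
\[
a(u,\varphi):=\int_\Omega\nabla u\cdot\nabla\varphi-\nu\int_Fu\varphi=0\qquad\text{for all }\varphi\in\V .
\]
Absence of trapped modes is the hypothesis under which the radiation and scattering problems are uniquely solvable, see \cite{KMV}, and \cite{KM} for a two-dimensional body touching the surface. We are interested in which shapes guarantee it.

John \cite{J} proved uniqueness when the obstacle lies inside the vertical cylinder through its waterline. For submerged bodies, Maz'ya \cite{Maz} gave a condition on the direction of the normal, see also \cite{H}. Vertical shells are treated in \cite{KuM}, and a criterion involving the Green function is given in \cite{MoM}. In two dimensions, Simon and Ursell \cite{SU} replaced John's vertical lines by lines inclined at $45^\circ$. There are related results for oblique waves \cite{KPES} and toroidal bodies \cite{SK}, but we know of no three-dimensional version valid for all frequencies and without symmetry.

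The first trapped mode was found by M.~McIver \cite{M96} for a pair of two-dimensional bodies. The three-dimensional structures of \cite{MM,MN} enclose a part of the free surface, and there is strong numerical evidence of trapping by a submerged torus \cite{MP}. Waves running round an island or a seamount can be very nearly trapped, but they leak energy to infinity, see \cite{LH,Po}. To our knowledge it was not known whether a fixed convex body can trap waves in open water.

Our uniqueness result holds under the following assumption.

\textbf{Condition 1.} The obstacle lies in the cone $\{r\le R+|y|\}$, where either $R=0$, or $R>0$ and $B\cap\{y=0\}$ is the disc $\{r\le R\}$.

Nothing is required of the shape or the number of the bodies inside the cone. Theorem \ref{uniq} states that Condition 1 excludes trapped modes for every $\nu$.

To describe the results in the opposite direction, let $K\subset\mathbb R^3$ be a convex body of revolution about the $y$-axis whose boundary is real-analytic and has positive Gaussian curvature. Suppose that the plane $y=0$ cuts $K$ above its widest section, in a disc of radius $R>0$. Let $R_*>R$ be the radius of the widest section, and let $\alpha\in(0,\pi/2)$ be the angle of the wedge of water at the waterline. Then $K\cap\{y\le0\}$ satisfies Condition 1 exactly when $\alpha\ge\pi/4$.

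\textbf{Condition 2.} We have $\alpha<\pi/4$ and $R_*\sin\alpha<R$.

Under Condition 2 we prove that $K$ can be made to support a trapped mode by an arbitrarily small $C^\infty$ deformation, which preserves the waterline and the positivity of the curvature (Theorem \ref{float}). Thus the angle in Condition 1 cannot be increased when $R>0$, and for the ball we obtain an exact threshold (Corollary \ref{ball}). The same construction gives \emph{totally submerged smooth convex bodies which trap waves} (Theorem \ref{sub}). The trapping bodies are obtained by non-axisymmetric deformations, and we do not decide whether a convex body of revolution can trap. Nor do we know whether the second inequality in Condition 2 is needed.

The mechanism is as follows. An edge wave with a large azimuthal number $m$ runs along the waterline and radiates exponentially little. If $\alpha<\pi/4$, a source on a circle $P$ further down the body radiates exponentially more than an equal source at the waterline. The edge wave itself is too weak at $P$ to exploit this. We therefore place a tiny ripple near the waterline, which converts a small part of the edge wave into an axisymmetric flow without waves. This flow reaches $P$ with no exponential loss. Ripples at $P$ then scatter it so as to cancel the radiation in all the harmonics $m,2m,3m,\dots$

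Tuning a boundary in order to keep an embedded eigenvalue is familiar for waveguides, where there are finitely many conditions to satisfy, see Nazarov \cite{N}. Here there are infinitely many, and there is no eigenvalue to start from. Our tools are John's vertical averaging, Agmon's weighted estimates \cite{Ag} and Maz'ya's multiplier identity.

In Section 2 we prove the uniqueness theorem. Section 3 contains estimates for a body of revolution at high frequency, and in Section 4 we use them to construct the trapping bodies. The estimate for axisymmetric flows is proved in the Appendix.

\section{Obstacles inside a cone.}

Following John, for $u\in\V$ and $x$ outside the horizontal projection of $B$ we put
\[
W_u(x)=\int_{-\infty}^0u(x,y)e^{\nu y}dy=\frac1\nu\Big(u(x,0)-\int_{-\infty}^0u_ye^{\nu y}dy\Big).
\]
This function belongs to $H^1$. For $\varphi=g(x)e^{\nu y}$ we have, on each such vertical line,
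\begin{equation}\label{vert}
\int_{-\infty}^0\nabla u\cdot\nabla\varphi\,dy-\nu(u\varphi)|_{y=0}=\nabla W_u\cdot\nabla g-\nu^2W_ug .
\end{equation}
We shall write a trapped mode in the classical form of a wave-free potential, $u=(\partial_y+\nu)A$, and compare its energy with that of a function in which the horizontal and vertical directions are interchanged. For a single azimuthal harmonic this is done in the next lemma.

\begin{lemma}\label{plane}
Let $R>0$, let $\Pi=\{(r,y):r>R,\ R-r<y<0\}$, and let $\Sigma$ be the sloping side of $\Pi$. Put $k=n^2-1/4$, where $n\ge0$ is an integer. Suppose that $w\in C^\infty(\overline\Pi)$,
\[
w_{rr}+w_{yy}=kr^{-2}w,\qquad w(r,0)=0,\qquad w/r,\ \nabla w,\ \nabla^2w\in L^2(\Pi).
\]
Then $p=w_y+\nu w$ satisfies
\[
\mathcal E:=\iint_\Pi\Big(|\nabla p|^2+\frac{kp^2}{r^2}\Big)dr\,dy+\int_\Sigma\frac{p^2}{2r}\,dr-\nu\int_R^\infty p(r,0)^2dr\ge0 .
\]
\end{lemma}

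\begin{proof}
In the integrations by parts below, the terms arising on a line $r=\mathrm{const}$ are bounded by $Cr\int(w^2/r^2+|\nabla w|^2)dy$. This tends to zero along a sequence $r\to\infty$, so we omit them. Put $q=w_r+\nu w$, $b(r)=w(r,R-r)$ and
\[
I_1=\iint_\Pi\frac{q^2}{r^2},\quad I_2=\iint_\Pi\frac{w^2}{r^4},\quad I_3=\int_R^\infty\frac{b^2}{r^3}dr,\quad J=-2\iint_\Pi\frac{wq}{r^3}.
\]
Let $\Lambda=k/r^2$ and $\mathbf e(f)=|\nabla f|^2+\Lambda f^2$. Since $w_{yy}^2-w_{rr}^2=\Lambda w(w_{yy}-w_{rr})$, we have
\[
\mathbf e(p)-\mathbf e(q)=\nu(\partial_y-\partial_r)\mathbf e(w)+\partial_y(\Lambda ww_y)-\partial_r(\Lambda ww_r)+\Lambda'wq .
\]
Integrate over $\Pi$. The first term on the right gives $\nu\int p(r,0)^2dr$, because $\partial_y-\partial_r$ is tangent to $\Sigma$. The next two give $\int\Lambda bb'dr=kI_3$, because $b(R)=0$. Hence
\begin{equation}\label{E}
\mathcal E=\iint_\Pi|\nabla q|^2+\int_\Sigma\frac{p^2}{2r}\,dr+k(I_1+J+I_3).
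\end{equation}

Let $n\ge1$, so that $k>0$. As $I_1+J\ge-I_2$, it suffices to show that $I_2\le I_3$. Put $\sigma=r+y-R$, so that $0<\sigma<r$ in $\Pi$. Multiply the inequality $\frac12(\partial_r^2+\partial_y^2)w^2\ge w_y^2$ by $\sigma/r^3$. Green's formula gives
\[
I_3\ge\iint_\Pi\frac{\sigma w_y^2}{r^3}+\iint_\Pi\Big(3-\frac{6\sigma}r\Big)\frac{w^2}{r^4}.
\]
The first Dirichlet eigenvalue of the unit disc exceeds $4$, so $\int_0^1tf'^2dt\ge4\int_0^1tf^2dt$ when $f(1)=0$. We apply this for fixed $r$ with $t=\sigma/r$, extending $w$ by zero to $y>0$, and get
\[
I_3\ge\iint_\Pi\Big(3-\frac{2\sigma}r\Big)\frac{w^2}{r^4}\ge I_2 .
\]

Let $n=0$, so that $k=-1/4$. Put $I_4=\iint_\Pi q_y^2$ and $I_5=\int_\Sigma p^2r^{-1}dr$. Since $q(r,0)=0$ and the depth of $\Pi$ is less than $r$, we have $I_1\le I_4/2$ and $\int_\Sigma q^2r^{-1}dr\le I_4$. On $\Sigma$ we have $b'=q-p$. Hardy's inequality then gives
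\[
I_3\le\int_R^\infty\frac{b'^2}r\,dr\le\frac{12}5I_4+\frac{12}7I_5 .
\]
Integration by parts gives $J=I_3-3I_2-2\nu\iint w^2/r^3\le I_3-3I_2$, while also $J\le2\sqrt{I_1I_2}$. Therefore
\[
J\le\tfrac16(I_3-3I_2)+\tfrac53\sqrt{I_1I_2}\le\tfrac16I_3+\tfrac{25}{18}I_1 .
\]
It follows that
\[
I_1+J+I_3\le\big(\tfrac{43}{36}+\tfrac{14}5\big)I_4+2I_5\le4I_4+2I_5,
\]
and \eqref{E} gives $\mathcal E\ge0$.
\end{proof}

\begin{theorem}\label{uniq}
Suppose Condition 1 is satisfied. Then there is no trapped mode for any $\nu>0$.
\end{theorem}

\begin{proof}
Let $u\in\V$ be a solution. Outside the cone it is smooth up to $F$. There we define
\[
A(x,y)=-\int_y^0e^{\nu(t-y)}u(x,t)\,dt .
\]
Then $u=A_y+\nu A$, and $A=0$ on $F$. Moreover $(\partial_y+\nu)\Delta A=0$, and on $F$ we have $\Delta A=A_{yy}=u_y-\nu u=0$. So $A$ is harmonic.

By \eqref{vert}, $W_u$ is a square integrable solution of the Helmholtz equation for large $r$. It vanishes there by Rellich's theorem. Hence $A(x,y)=\int_0^\infty e^{-\nu t}u(x,y-t)dt$ for large $r$, and $\nabla A$ is square integrable there. So are $\nabla^2A$, by odd reflection and interior estimates, and $A/y$, by Hardy's inequality.

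Fix $R'>R$. Expand $A$ in a Fourier series in $\theta$ and write a coefficient as $r^{-1/2}w$. Lemma \ref{plane} applies to $w$, with $R'$ in place of $R$. The corresponding coefficient of $u$ is $v=r^{-1/2}p$, and
\[
rv_r^2=p_r^2-\frac{p^2}{4r^2}-\partial_r\Big(\frac{p^2}{2r}\Big).
\]
Thus $\mathcal E=\iint_\Pi(|\nabla v|^2+n^2v^2/r^2)\,r\,dr\,dy-\nu\int v(r,0)^2r\,dr$. Summing over the harmonics and letting $R'\downarrow R$, we obtain
\[
\int_{\{R-r<y<0\}}|\nabla u|^2\ge\nu\int_Fu^2=\int_\Omega|\nabla u|^2 .
\]
So $\nabla u=0$ in the non-empty part of $\Omega$ inside the cone. Hence $u$ is constant, and $u=0$ since $u\in L^2(F)$.
\end{proof}

\section{Problem for a body of revolution.}

Let $K$ be as in the Introduction, scaled so that $R=1$. We identify axisymmetric sets with their sections in the $(r,y)$ half-plane. Let $s$ be the arc length on the meridian of $\partial K$, measured downwards from $O=(1,0)$. The upper part of $\partial K$ is a graph $y=-H(r)$ with $H$ convex. From now on $m$ is a sufficiently large integer, $n\in\{m,2m,\dots\}$, and $c,C$ are positive constants independent of $m$ and $n$. We treat two cases together.

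\emph{Case I.} Condition 2 holds, $B=K\cap\{y\le0\}$, and $\mu_0=\sin\alpha$.

\emph{Case II.} The body $B$ is obtained from $K$ by replacing $H$ with $\frac hm\Theta(\frac mhH)$. Here $\Theta$ is smooth and convex, $\Theta(t)=1$ for $t\le0$, and $\Theta(t)=t$ for $t\ge2$. Thus $B$ is smooth, convex and submerged, with a flat top $r\le1$ at depth $h/m$. We put $\mu_0=\tanh h$, where $h\in(0,1)$ is fixed and small.

In both cases we can fix $\mu>\mu_0$ and $R_1>R_*$ such that
\begin{equation}\label{mu}
\mu<\cos\alpha,\qquad\mu R_1<1 .
\end{equation}
Fix also $L\ge1$ such that the arc $s\ge L/(2m)$ belongs to $S$. Let $D=\Omega\cap\{r<R_1\}$, and let $\Omega_\delta$ be the part of $\Omega$ which lies above the body and has $|r-1|<\delta$. After magnification by the factor $m$, the sections of $\Omega$ are uniformly Lipschitz, and uniformly smooth away from the corner $O$ of Case I. In particular,
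\begin{equation}\label{trace}
m\int_{F\cap\overline G}u^2\le\epsilon\int_G|\nabla u|^2+C_\epsilon m^2\int_Gu^2
\end{equation}
for every $\epsilon>0$, where $G=\Omega_\delta$ or $G=D\cap\{y>-d\}$ with $\delta,d$ fixed.

A function has \emph{order} $l$ if it is of the form $u=u_*(r,y)\cos l\theta$. A vector or matrix field has order $l$ if it is invariant under the reflection $\theta\mapsto-\theta$ and its cylindrical components are combinations of $\cos l\theta$ and $\sin l\theta$. For a function of order $n$,
\begin{equation}\label{centr}
n^2\int_Gu^2/r^2\le\int_G|\nabla u|^2\quad\text{on every axisymmetric set }G.
\end{equation}
Let $\V_l$ be the space of $u\in\V$ of order $l$ such that $W_u=0$ for $r>R_1$. For these functions we have John's inequality
\begin{equation}\label{john}
\nu u(x,0)^2\le\frac12\int_{-\infty}^0u_y^2\,dy,\qquad r>R_1 .
\end{equation}
We write $\|\cdot\|_G$ for the norm in $L^2(G)$, and $\langle f,\varphi\rangle=\int_\Omega f\cdot\nabla\varphi$ for a vector field $f$.

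We now choose the frequency:
\begin{equation}\label{nu}
\nu=\min\Big\{\int_D|\nabla u|^2\Big/\int_{F\cap\overline D}u^2:\ u\in H^1(D)\text{ of order }m\Big\}.
\end{equation}
The minimum is attained, by \eqref{centr} and compactness of the trace. Let $\Psi=\Psi_*\cos m\theta$ be a minimiser with $\Psi_*>0$ and $\|\nabla\Psi\|_D=1$. We have
\begin{equation}\label{nub}
cm\le\nu\le(\mu_0+o(1))m\le\mu m .
\end{equation}
The lower bound follows from \eqref{trace} and \eqref{centr}. For the upper bound in Case I, take for $u_*$ the Stokes edge wave $\exp(-m(r-1)\cos\alpha+my\sin\alpha)$, cut off outside a neighbourhood of $O$. In Case II take $u_*=g(r)\cosh(my+h)$ above the flat top, with $g\in C_0^\infty(1-\epsilon,1)$ and $\epsilon$ arbitrarily small.

Next we choose the point $P=(r_P,y_P)$ on the meridian. Consider the regular wave
\[
\phi_n^{i}=e^{\psi}\cos n\theta,\qquad e^{\psi(r,y)}=\frac{J_n(\nu r)e^{\nu y}}{J_n(\nu r_P)e^{\nu y_P}},\qquad r\le R_1.
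\]
By \eqref{mu} and Debye's asymptotics, $\psi_r=(n^2/r^2-\nu^2)^{1/2}(1+O(1/n))$ uniformly for $0<r\le R_1$. At $O$ we therefore have
\[
\partial_s\psi\ge n\big(\sqrt{1-\mu^2}\cos\alpha-\mu\sin\alpha\big)-C\ge cn .
\]
This is where $\mu<\cos\alpha$, and so the angle $\pi/4$, enters. Fix $P$, with coordinate $s_P>0$, so close to $O$ that $\partial_s\psi\ge cn$ on $[0,2s_P]$. Let $\mathcal C$ be a narrow closed sector around the tangent vector at $P$ directed towards $O$. Let $T_2$ be the intersection of $\overline\Omega\cap(P+\mathcal C)$ with a small closed disc centred at $P$. We choose them, independently of $m$ and $n$, so that
\begin{equation}\label{sector}
\psi\le-cn|X-P|\quad\text{on }T_2 ,
\end{equation}
where distances from $P$ are taken in the meridian plane. Finally, fix small $\delta_1,c_1>0$ such that
\begin{equation}\label{gain}
\psi(1+2\delta_1,0)\le-3c_1n .
\end{equation}
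Let $\Omega^+$ be the part of $\Omega$ above the body with $r<1+2\delta_1$. We may assume that $\dist(\Omega^+,T_2)>2\delta_1$. Put $d=H(1+\delta_1)$.

A bounded axisymmetric Lipschitz function $\omega$ will be called a \emph{weight} if it is constant on $\Omega^+$, constant for $r\ge R_1$, and satisfies
\begin{equation}\label{weight}
|\nabla\omega|^2+\nu^2\mathbf 1_{\{y>-d\}}\le(1-c)n^2/r^2\quad\text{in }D.
\end{equation}
By \eqref{mu}, $\omega=0$ is a weight. Multiplication by $e^{\pm\omega}$ preserves $\V_n$, and we have Agmon's identity
\begin{equation}\label{agmon}
a(u,e^{-2\omega}u)=a(v,v)-\int_\Omega|\nabla\omega|^2v^2,\qquad v=e^{-\omega}u .
\end{equation}

\begin{lemma}\label{basic}
Let $0<\delta\le\delta_1$ be fixed and let $\omega$ be a weight. Then
\[
a(v,v)-\int_\Omega|\nabla\omega|^2v^2\ge c_\delta\|\nabla v\|_\Omega^2-Cm^2\|v\|_{\Omega_\delta}^2,\qquad v\in\V_n .
\]
The same holds for $v\in H^1(D)$ of order $n$, with $\Omega$ replaced by $D$ and $a$ by the corresponding form $a_D$.
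\end{lemma}

\begin{proof}
For $r>R_1$ use \eqref{john}, and on $\Omega_\delta$ use \eqref{trace}. On the rest of $F$ use
\[
\int_{-l}^0(v_y^2+k^2v^2)\,dy\ge k\tanh(kl)\,v(x,0)^2 .
\]
For $1+\delta<r<R_1$ take $l=H(1+\delta)\le d$ and $k^2=\nu^2+c'n^2$ with $c'$ small. For $r<1-\delta$ in Case II take $l=h/m$ and $k=(1+\delta/2)m$. By \eqref{nub}, in both instances $k\tanh(kl)\ge(1+c_\delta)\nu$. Also $k^2+|\nabla\omega|^2\le(1-c_\delta)n^2/r^2$ on the segment. The remaining part of $D$ is covered by \eqref{weight} and \eqref{centr}.
\end{proof}

\begin{lemma}\label{ground}
Let $\delta>0$ be small and fixed.

(i) We have $\|\nabla\Psi\|_{D\setminus\Omega_\delta}\le e^{-c_\delta m}$. On $\Omega_\delta$ we have $e^{-C\delta m}\le\Psi_*\le e^{C\delta m}$, with $C$ independent of $\delta$.

(ii) There are a fixed $\delta'\in(0,\delta)$ and arcs $\Gamma_1\subset\{L/m\le s\le2L/m\}$, $\Gamma_2\subset\{\delta'\le s\le\delta\}$, each of length $c_\delta/m$, on which
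\[
|\partial_s\Psi_*|\ge c_\delta m\Psi_*,\qquad|\partial_s^k\Psi_*|\le C_km^k\Psi_*,\quad k\ge1 .
\]
\end{lemma}

\begin{proof}
(i) Apply \eqref{agmon} for $a_D$ to $\Psi$, with $\omega=-\epsilon m\min\{\delta/2,\dist(X,\Omega_{\delta/2})\}$. The left side is zero. For small $\epsilon$, Lemma \ref{basic} with zero weight and \eqref{centr} give $\|\nabla(e^{-\omega}\Psi)\|_D\le C_\delta$. This proves the decay. They also give $c_\delta\le m\|\Psi\|_{\Omega_\delta}\le C$.

Harnack's inequality holds for $\Psi_*$ on the scale $1/m$ up to the boundary, since the boundary term in Moser's iteration is absorbed by the trace inequality. Any two points of $\Omega_\delta$ are joined by a chain of $O(\delta m)$ cells of size $1/m$. This gives the two-sided bound.

(ii) The upper bounds follow from Harnack's inequality and local regularity. By (i), $\log\Psi_*$ drops by at least $c_\delta m$ between $s=\delta'$ and $s=\delta$ if $\delta'$ is small enough. Since $|\partial_s^2\log\Psi_*|\le Cm^2$, the arc $\Gamma_2$ exists.

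If $\Gamma_1$ did not exist, then $m^{-1}\partial_s\log\Psi_*\to0$ uniformly on $[L/m,2L/m]$ along a sequence of $m$. Magnify by $m$ about $O$, normalise, and pass to a subsequence. In the limit we get a solution of $\Delta E=E$ in a plane domain, with $E=1$ and $\partial_NE=0$ on a segment of a line inclined at the angle $\alpha$, and with $E_y/E$ constant on the free surface. By unique continuation $E=\cosh t$, where $t$ is the signed distance from the line. But then $E_y/E=\cos\alpha\tanh t$ is not constant on the free surface.
\end{proof}

The form $a$ is nearly degenerate on $\V_m$, so we modify it there. Put
\[
\ell(u)=\int_{\Omega_{1/m}}\Psi u,\qquad a_m(u,v)=a(u,v)+\ell(u)\ell(v),\qquad a_n=a\quad(n\ge2m).
\]

\begin{lemma}\label{coerc}
There are numbers $\gamma_m=e^{-o(m)}$ such that, for every weight $\omega$ and every $u\in\V_n$,
\[
\|e^{-\omega}\nabla u\|^2_{\Omega\setminus\Omega^+}+\gamma_m\|e^{-\omega}\nabla u\|_\Omega^2\le C\,a_n(u,e^{-2\omega}u).
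\]
\end{lemma}

\begin{proof}
We first show that $a_n(u,u)\ge\gamma_m\|\nabla u\|_\Omega^2$. By Lemma \ref{basic} it suffices to estimate $\|u\|_{\Omega_\delta}$. By \eqref{john}, $a(u,u)\ge a_D(u,u)$. If $n\ge2m$, the definition \eqref{nu} gives $a_D(u,u)\ge(n^2-m^2)\int_Du^2/r^2$, which is enough.

If $n=m$, write $u=\Psi w$ with $w$ axisymmetric. Testing the equation for $\Psi$ with $\Psi w^2$ gives $a_D(u,u)\ge\int_{\Omega_\delta}\Psi^2|\nabla w|^2$, first for smooth $u$ with compact support away from the axis, and then by density. The number $\ell(u)/\ell(\Psi)$ is a weighted mean of $w$ over $\Omega_{1/m}$, and the Poincar\'e constant of $\Omega_\delta$ is at most $m^C$. So Lemma \ref{ground}(i) gives $m^2\|u\|^2_{\Omega_\delta}\le e^{C\delta m}a_m(u,u)$. Here $\delta$ is arbitrarily small, which proves the claim.

Now let $v=e^{-\omega}u$. With $\rho=\min\{\delta_1,\dist(X,\Omega_{\delta_1})\}$ put
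\[
g=\frac{e^{\epsilon n\rho}-1}{e^{\epsilon n\delta_1}-1},\qquad v_1=v\cos\frac{\pi g}2,\qquad v_2=v\sin\frac{\pi g}2 .
\]
The function $v_1$ is supported where $\omega$ is constant, and $v_2=0$ on $\Omega_{\delta_1}$. By \eqref{agmon}, the claim and Lemma \ref{basic},
\[
a_n(u,e^{-2\omega}u)\ge\gamma_m\|\nabla v_1\|_\Omega^2+c\|\nabla v_2\|_\Omega^2-\frac{\pi^2}4\int_D|\nabla g|^2v^2 .
\]
We have $|\nabla g|\le\epsilon n(g+2e^{-\epsilon n\delta_1})$ and $g|v|\le|v_2|$. For small fixed $\epsilon$ the last term is therefore absorbed, by \eqref{centr}. Finally $v_2=v$ outside $\Omega^+$, and \eqref{centr} allows us to replace $\nabla v$ by $e^{-\omega}\nabla u$.
\end{proof}

For a field $f\in L^2$ of order $n$, let $\mathcal R_nf\in\V_n$ be the solution of $a_n(\mathcal R_nf,\varphi)=\langle f,\varphi\rangle$, $\varphi\in\V_n$. Lemma \ref{coerc} gives $\|\mathcal R_nf\|_\V\le e^{o(m)}\|f\|_\Omega$. With the weight $-\epsilon n\min\{\delta_1,\dist(X,\Omega^+)\}$ it also gives
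\begin{equation}\label{decay}
\|\nabla\mathcal R_nf\|_{\Omega\cap\{\dist(X,T_2)<\delta_1\}}\le e^{-c_0m}\|f\|_\Omega\quad\text{if }\operatorname{supp}f\subset\overline{\Omega^+} .
\end{equation}

Let $\widehat\Psi=\chi\Psi$, where $\chi$ is a fixed smooth axisymmetric cut-off function, equal to $1$ on $\Omega_{\delta_1}$ and to $0$ outside $\Omega_{2\delta_1}$. Then $a(\widehat\Psi,\cdot)=\langle f_\Psi,\cdot\rangle$ on $\V$, where
\[
f_\Psi=\Psi\nabla\chi+\frac rm(\nabla\chi\cdot\nabla\Psi_*)\sin m\theta\;\mathbf e_\theta .
\]
Put $\Psi'=\widehat\Psi-\mathcal R_mf_\Psi$. By Lemma \ref{ground}(i) and local regularity,
\begin{equation}\label{quasi}
\|f_\Psi\|_{C^{1/2}(\overline\Omega)}+\|\Psi'-\widehat\Psi\|_\V\le e^{-c_0m}.
\end{equation}
We fix $c_0\in(0,c_1)$ for which \eqref{decay} and \eqref{quasi} hold. It does not depend on the parameter $\delta$ used to choose the arcs $\Gamma_1,\Gamma_2$.

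The radiation of a source is measured by the function $\phi_n=\phi_n^i+\phi_n^s$ on $D$, where $\phi_n^s\in\V_n$ is defined by
\[
a_n(\phi_n^s,\varphi)=-\int_S\varphi\,\partial_N\phi_n^i,\qquad\varphi\in\V_n .
\]

\begin{lemma}\label{rad}
Let $f\in L^2$ have order $n$ and be supported in $\overline{\Omega^+}\cup T_2$. Suppose that $\langle f,\phi_n\rangle=0$ and, if $n=m$, that $\langle f,\Psi'\rangle=0$. Then $v=\mathcal R_nf$ satisfies $a(v,\varphi)=\langle f,\varphi\rangle$ for all $\varphi\in\V$.
\end{lemma}

\begin{proof}
If $n=m$, then $\ell(v)\ell(\Psi)=\langle f,\widehat\Psi\rangle-\langle f_\Psi,v\rangle=\langle f,\Psi'\rangle=0$. So for every $n$ the equation holds when $\varphi\in\V_n$.

Only test functions of order $n$ matter. Extend $\phi_n^i$ to $r>R_1$ in the form $g(x)e^{\nu y}$, with $g$ of order $n$ and compactly supported. Every $\varphi\in\V$ of order $n$ is the sum of an element of $\V_n$, a multiple of $\phi_n^i$, and a function $g_1(x)e^{\nu y}$ with $g_1\in H^1$ vanishing for $r<R_1$. For the last summand both sides vanish, by \eqref{vert}. For $\phi_n^i$ we use \eqref{vert} in $r>R_1$ and Green's formula in $D$. The term on $r=R_1$ vanishes with $W_v$, and we get
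\[
a(v,\phi_n^i)=\int_Sv\,\partial_N\phi_n^i=-a_n(v,\phi_n^s)=-\langle f,\phi_n^s\rangle=\langle f,\phi_n^i\rangle.\qedhere
\]
\end{proof}

\begin{lemma}\label{phi}
For all $n\in\{m,2m,\dots\}$ we have
\begin{gather}
\|\nabla\phi_n\|_{\Omega^+}\le e^{-c_1n},\qquad|\nabla\phi_n|\le Cne^{-cn|X-P|}\ \text{ on }T_2,\label{phiup}\\
\partial_s(\phi_n)_*\ge cn\quad\text{on the arc }|s-s_P|\le1/n.\label{philow}
\end{gather}
\end{lemma}

\begin{proof}
Let $t(X)$ be the signed distance from the tangent line to the meridian at $P$, with $t\le0$ on the body. Both components of $\nabla t$ are positive. Let $\bar r$ be the point of $[1,R_1]$ nearest to $r$. Fix $R_2\in(R_*,R_1)$ and a small $\epsilon>0$, and put
\begin{align*}
\omega_0&=\psi(R_2,y_P),\\
\omega_1&=\psi(\bar r,\min\{y,-d\})-\epsilon n\,t(X)+\epsilon^2n|X-P|,\\
\omega_2&=\omega_0-(1-\epsilon)\big(\psi(R_1,0)-\psi(\bar r,0)\big),\\
\omega&=\max\big\{-2c_1n,\ \omega_2,\ \min\{\omega_0,\omega_1\}\big\}.
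\end{align*}
Each of these functions satisfies \eqref{weight}. For $\omega_1$ in $r>1$ the reason is that the term $-\epsilon nt$ lowers $|\nabla\omega_1|^2$ by at least $c\epsilon n^2$; the other cases are immediate. Note that $\omega_0\ge cn$ and $\omega_2\le\psi(\bar r,y_P)-cn$. Hence $\omega=\omega_0$ for $r\ge R_1$, and $\omega=\omega_1$ in a fixed neighbourhood of $P$. By \eqref{gain}, $\omega=-2c_1n$ on $\Omega^+$. So $\omega$ is a weight.

On $S$ we have $|\nabla\phi_n^i|\le Cne^{\psi(\bar r,y)}$ and $\psi(\bar r,y)\le\omega_0-cn$. Since $t\le0$ on $S$, it follows that
\[
e^{-\omega}|\nabla\phi_n^i|\le Cne^{-cn|X-P|}\ \text{ on }S\setminus\overline{\Omega^+},\qquad e^{-\omega}|\nabla\phi_n^i|\le Cne^{-c_1n}\ \text{ on }S\cap\overline{\Omega^+}.
\]
For $v$ of order $n$ we have the trace inequality $n\int_{S\cap\overline G}v^2\le C\|\nabla v\|_G^2$, with $G=\Omega$ or $G=\Omega\setminus\Omega^+$. Therefore
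\[
a_n(\phi_n^s,e^{-2\omega}\phi_n^s)\le C\|e^{-\omega}\nabla\phi_n^s\|_{\Omega\setminus\Omega^+}+Cne^{-c_1n}\|e^{-\omega}\nabla\phi_n^s\|_\Omega .
\]
Lemma \ref{coerc} now gives
\begin{equation}\label{phis}
\|e^{-\omega}\nabla\phi_n^s\|_{\Omega\setminus\Omega^+}\le C,\qquad\|e^{-\omega}\nabla\phi_n^s\|_\Omega\le e^{o(m)} .
\end{equation}
The second bound and \eqref{gain} imply the first estimate in \eqref{phiup}. The first bound, together with \eqref{centr} and local estimates in meridian discs of radius $1/n$, gives $|\nabla\phi_n|\le Cn\exp(\psi+2\epsilon n|X-P|)$ on $T_2$. By \eqref{sector}, this is the second estimate in \eqref{phiup} if $\epsilon$ is small.

Suppose that \eqref{philow} fails along a sequence of pairs $(m,n)$ with $m\to\infty$. Magnify by $n$ about $P$ and pass to a subsequence. The domain converges to the half-plane $\{(\sigma,t):t>0\}$, and $e^\psi\to e^{p\sigma+qt}$, where $p,q\ge c$ and $p^2+q^2=r_P^{-2}$. By \eqref{phis}, $(\phi_n^s)_*$ converges locally in $C^1$, up to the boundary, to a function $w$ such that
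\[
\Delta w=r_P^{-2}w,\qquad w_t|_{t=0}=-qe^{p\sigma},\qquad e^{-\omega_\infty}w\in H^1 .
\]
Here $\omega_\infty=p\sigma+(q-\epsilon)t+\epsilon^2(\sigma^2+t^2)^{1/2}$. Since $\sup|\nabla\omega_\infty|<1/r_P$, Agmon's identity shows that there is only one such $w$. Thus $w=e^{p\sigma-qt}$, and $n^{-1}\partial_s(\phi_n)_*\to2pe^{p\sigma}$ uniformly for $|\sigma|\le1$. This is a contradiction.
\end{proof}

It remains to treat order zero. Let $\mathcal B$ be the Banach space of smooth functions $b(s)$ supported in $\Gamma_1\cup\Gamma_2$ for which
\[
\|b\|_{\mathcal B}=\sup_{k\ge0}\frac{\|b\|_{C^k}}{A_km^k}<\infty .
\]
The numbers $A_k$, independent of $m$, are chosen in the Appendix. Fix a small neighbourhood $G_P$ of $P$ in $\Omega$. By local regularity and the Riesz theorem, there is an axisymmetric $g_P\in L^2(G_P)$ such that $\int g_Pv=\partial_sv(P)$ for every axisymmetric $v\in H^1(G_P)$ which is harmonic and satisfies the Neumann condition on $S$.

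\begin{theorem}\label{zero}
Let $\delta$ in Lemma \ref{ground} be fixed. For every $\lambda\in\mathbb R$ and every field $f\in L^2$ of order $0$ supported in $\overline{\Omega^+}\cup T_2$, there are $v\in\V_0$ and $b\in\mathcal B$ such that
\begin{gather*}
a(v,\varphi)+\int_Sb\,\partial_s\varphi=\langle f,\varphi\rangle\quad(\varphi\in\V),\qquad\int g_Pv=\lambda,\\
\|v\|_\V+\|b\|_{\mathcal B}\le e^{C_\delta\log^2m}\big(\|f\|_\Omega+|\lambda|\big).
\end{gather*}
\end{theorem}

The integral over $S$ is defined by integration by parts. The proof is given in the Appendix. We denote by $(U,b_U)$ a pair obtained for $f=0$ and $\lambda=1$. Thus $U$ is an axisymmetric flow without waves, driven from $\Gamma_1\cup\Gamma_2$, and $\partial_sU(P)=1$.

\section{Convex bodies supporting trapped modes.}

Let $V$ be a smooth vector field, small in $C^1$ and compactly supported in $\{y<0\}$. After a change of variables, problem \eqref{P} for the body $(\mathrm{id}+V)(B)$ becomes
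\begin{equation}\label{pull}
a(u,\varphi)+\langle Q(V)\nabla u,\varphi\rangle=0,\qquad\varphi\in\V,
\end{equation}
where
\[
Q(V)=\det(I+DV)\,(I+DV)^{-1}(I+DV)^{-T}-I=Q_1(V)+Q_2(V).
\]
Here $Q_1(V)=(\Div V)I-DV-DV^T$, and $Q_2$ is a power series in $DV$ starting with quadratic terms. If $u$ solves \eqref{P} near the support of $V$, then Hadamard's formula holds for smooth $\varphi$:
\begin{equation}\label{had}
a(V\cdot\nabla u,\varphi)+\langle Q_1(V)\nabla u,\varphi\rangle=\int_S(V\cdot N)\,\nabla u\cdot\nabla\varphi .
\end{equation}
Indeed, the integrand on the left equals $\Div(V\,\nabla u\cdot\nabla\varphi)-\nabla u\cdot\nabla(V\cdot\nabla\varphi)$.

Fix $\eta>0$, small compared with $c_0$, and put $M=e^{\eta m}$. Choose $\delta\ll\delta_1$ in Lemma \ref{ground} so that $M^{-1}\le\Psi_*\le M$ near $\Gamma_1\cup\Gamma_2$. In this section the exponents in $M^C$ do not depend on $\eta$. Factors $m^C$ and $e^{o(m)}$ are less than $M$ for large $m$.

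We use three kinds of deformations. Extend $s$ and $N$ as constants along the normals to $S$, and let $\varrho$ be the signed distance from $S$. Let $\zeta_1$ be a smooth function with small support and $\zeta_1(0)=1$. Let $\chi_i(s)\ge0$ be a standard cut-off function supported in $\Gamma_i$ and equal to $1$ on its middle half. Let $\zeta_2\ge0$ be smooth, supported in the interior of $\mathcal C$ and in the unit disc, and positive somewhere on the bisector of $\mathcal C$. For $b\in\mathcal B$ and $n=jm$, $j\ge1$, put
\begin{align*}
V[b]&=\frac{2b(s)}{\partial_s\Psi_*(s)}\,\zeta_1(m\varrho)\cos m\theta\;N,\qquad Z_0=\chi_1(s)\zeta_1(m\varrho)N,\\
Z_j&=n^{-3/2}\zeta_2\big(Mn(X-P)\big)\cos n\theta\;N .
\end{align*}
In $\overline\Omega$, the first two fields are supported in a closed neighbourhood $T_1$ of $\Gamma_1\cup\Gamma_2$ of width $c/m$. This set is at distance at least $c/m$ from $F$, and $\widehat\Psi=\Psi$ near it. The fields $Z_j$, $j\ge1$, are supported in $T_2$, and $\|DZ_j\|_{C^{1/2}}\le M^C$ uniformly in $j$.

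Let $\mathcal Y$ be the space of fields $f=\sum_{j\ge0}f_j$, where $f_j$ has order $jm$ and is supported in $\overline{\Omega^+}\cup T_2$, with the norm $\sum2^j\|f_j\|_{C^{1/2}(\overline\Omega)}$. Let $\mathcal X$ be the space of $\xi=(w,b,z_0,z_1,\dots)$, where $w=\sum_{j\ge0}w_j$, $w_j\in\V_{jm}$, $b\in\mathcal B$ and $z_j\in\mathbb R$, with the norm
\[
\|\xi\|=\|b\|_{\mathcal B}+\sum_{j\ge0}2^j\big(\|w_j\|_\V+\|\nabla w_j\|_{C^{1/2}(T_1\cup T_2)}+|z_j|\big).
\]
For $\xi\in\mathcal X$ we put $V_1=V[b]+z_0Z_0$, $V_2=\sum_{j\ge1}z_jZ_j$ and
\[
\mathcal A\xi=a(w,\cdot)+\langle Q_1(V_1)\nabla\widehat\Psi+Q_1(V_2)\nabla U,\cdot\rangle\in\V^* .
\]

\begin{lemma}\label{onto}
For every $f\in\mathcal Y$ there is $\xi\in\mathcal X$ with $\mathcal A\xi=\langle f,\cdot\rangle$ and $\|\xi\|\le M^C\|f\|$. Moreover, there is $\xi^0$ with $\mathcal A\xi^0=0$ and $\|\xi^0\|\le M^C$, whose only non-zero components are $b,w_0,w_2,z_2$, such that $w_0=U$ on $T_2$ and
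\begin{equation}\label{kernel}
|z_2|+\|\nabla w_2\|_{C^{1/2}(T_2)}\le M^Ce^{-c_0m}.
\end{equation}
\end{lemma}

\begin{proof}
We solve the equation order by order. In each order the H\"older bound for $\nabla w_j$ follows from the bound in $\V$ by the three-dimensional Schauder estimate near $T_1\cup T_2$. The constant in that estimate is at most $m^C$ and does not depend on $j$.

\emph{Order $0$.} Take $(v,b)$ from Theorem \ref{zero} for $f_0$ and $\lambda=0$. Let $w_0$ be the sum of $v$ and the axisymmetric part of $V[b]\cdot\nabla\widehat\Psi$. For axisymmetric $\varphi$, the right side of \eqref{had} with $V=V[b]$ and $u=\widehat\Psi$ equals $\int_Sb\,\partial_s\varphi$. So the equation of order $0$ holds. The remaining part of $Q_1(V[b])\nabla\widehat\Psi$ has order $2m$ and is supported in $T_1$. We subtract it from $f_2$.

\emph{Order $n=jm$, $j\ge2$.} The field $f_j$ is continuous and vanishes outside $\overline{\Omega^+}\cup T_2$, so it vanishes at $P$. Hence $|f_j|\le\|f_j\|_{C^{1/2}}|X-P|^{1/2}$ on $T_2$, and \eqref{phiup} gives
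\begin{equation}\label{num}
|\langle f_j,\phi_n\rangle|\le Cn^{-3/2}\|f_j\|_{C^{1/2}} .
\end{equation}
The $C^2$ norm of $U$ near $T_2$ is at most $e^{o(m)}$, so $\partial_sU\ge1/2$ on $S\cap\operatorname{supp}Z_j$. Since $\phi_n$ solves \eqref{P} near $T_2$, we have $a(Z_j\cdot\nabla U,\phi_n)=0$. Then \eqref{had} and \eqref{philow} give
\begin{equation}\label{den}
\langle Q_1(Z_j)\nabla U,\phi_n\rangle=\int_S(Z_j\cdot N)\,\partial_sU\,\partial_s\phi_n\ge cM^{-1}n^{-3/2}.
\end{equation}
The powers of $n$ in \eqref{num} and \eqref{den} agree. So there is $z_j$, with $|z_j|\le CM\|f_j\|_{C^{1/2}}$, such that $\tilde f_j=f_j-z_jQ_1(Z_j)\nabla U$ satisfies $\langle\tilde f_j,\phi_n\rangle=0$. Put $w_j=\mathcal R_n\tilde f_j$ and apply Lemma \ref{rad}.

\emph{Order $m$.} Put $\tilde f_1=f_1-z_0Q_1(Z_0)\nabla\widehat\Psi-z_1Q_1(Z_1)\nabla U$. The conditions $\langle\tilde f_1,\Psi'\rangle=\langle\tilde f_1,\phi_m\rangle=0$ form a linear system for $(z_0,z_1)$. By \eqref{had},
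\[
\langle Q_1(Z_0)\nabla\widehat\Psi,\widehat\Psi\rangle=\int_S\chi_1|\nabla\Psi|^2\ge M^{-C}.
\]
The estimates \eqref{num} and \eqref{den} hold for $j=1$ as well. In view of \eqref{quasi}, both diagonal entries of the system are thus at least $M^{-C}$. The off-diagonal entries are at most $M^Ce^{-c_0m}$ in modulus, by \eqref{phiup}, \eqref{quasi} and the fact that $\widehat\Psi=0$ on $T_2$. For small $\eta$ the system has a solution bounded by $M^C\|f_1\|_{C^{1/2}}$. Put $w_1=\mathcal R_m\tilde f_1$ and apply Lemma \ref{rad}.

To obtain $\xi^0$, repeat the construction with $f=0$, starting from $(v,b)=(U,b_U)$. The only source that arises has order $2m$ and is supported in $T_1\subset\overline{\Omega^+}$. The first estimate in \eqref{phiup} gives the bound for $z_2$, and then \eqref{decay} gives the bound for $w_2$.
\end{proof}

\begin{lemma}\label{main}
Let $p\ge2$ be an integer. In both Cases I and II, for all large $m$ there is a $C^\infty$ field $V$, compactly supported in $\{y<0\}$, such that \eqref{pull} has a non-zero solution $u\in\V$. On $S$ the field is supported in the arc $s\ge L/m$, and $\|V\|_{C^p}\to0$ as $m\to\infty$.
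\end{lemma}

\begin{proof}
Put $\tau=e^{-c_0m/2}$. We look for a solution in the form
\[
u=\widehat\Psi+\tau w,\qquad V=\tau V_1+V_2 .
\]
The fields $V_1$ and $V_2$ have disjoint supports, and $\widehat\Psi=0$ on $T_2$. After division by $\tau$, equation \eqref{pull} becomes $\mathcal A\xi+\langle\mathcal N(\xi),\cdot\rangle=0$, where
\begin{align*}
\mathcal N(\xi)={}&\tau^{-1}f_\Psi+\tau^{-1}Q_2(\tau V_1)\nabla\widehat\Psi+Q(\tau V_1)\nabla w\\
&+Q_1(V_2)\nabla(w-U)+Q_2(V_2)\nabla w .
\end{align*}
A product of fields of orders $im$ and $jm$ has components of orders $(i+j)m$ and $|i-j|m$ only, and these are obtained by averaging over rotations. So the norm $\sum2^j\|\cdot\|_{C^{1/2}}$ is submultiplicative up to an absolute constant. It now follows from \eqref{quasi} and \eqref{kernel} that $\mathcal N$ maps the ball $\|\xi-\xi^0\|\le\tau^{1/2}$ into $\mathcal Y$, and that on this ball
\[
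\|\mathcal N(\xi^0)\|\le M^C\tau,\qquad\|\mathcal N(\xi)-\mathcal N(\xi')\|\le M^C\tau^{1/2}\|\xi-\xi'\| .
\]

We use the iteration of Graves \cite{Gr}. By Lemma \ref{onto}, choose successively the increments satisfying
\[
\mathcal A(\xi^1-\xi^0)=-\langle\mathcal N(\xi^0),\cdot\rangle,\qquad\mathcal A(\xi^{k+1}-\xi^k)=\langle\mathcal N(\xi^{k-1})-\mathcal N(\xi^k),\cdot\rangle .
\]
If $\eta$ is small, then $M^C\tau^{1/2}\to0$, and so $\|\xi^{k+1}-\xi^k\|\le2^{-k-1}\tau^{1/2}$. The iterates stay in the ball and converge to a solution $\xi$. We have $u\ne0$, since $\|\nabla\widehat\Psi\|_\Omega\to1$ and $\tau\|w\|_\V\to0$.

Finally, $|z_j|\le C2^{-j}\tau^{1/2}$ for $j\ge1$. Together with Lemma \ref{ground}(ii) this gives, for every $k$,
\[
\|V\|_{C^k}\le C_km^kM^C\tau+C_k\tau^{1/2}\sum_{j\ge1}2^{-j}(Mjm)^k<\infty .
\]
So $V$ is smooth. For $k=p$ the right side tends to zero if $\eta$ was chosen small enough in terms of $p$ and $c_0$.
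\end{proof}

\begin{theorem}\label{float}
Suppose Condition 2 is satisfied. Then every $C^\infty$ neighbourhood of $\partial K$ contains the boundary of a convex body $K'$ with the following properties. The surface $\partial K'$ is smooth and has positive curvature. It coincides with $\partial K$ near and above the waterline. The obstacle $K'\cap\{y\le0\}$ supports a trapped mode for some $\nu>0$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{main} in Case I, with $p$ and then $m$ large, and put $K'=(\mathrm{id}+V)(K)$.
\end{proof}

\begin{theorem}\label{sub}
For every $\nu>0$ there is a totally submerged convex body with $C^\infty$ boundary which supports a trapped mode. If $\nu$ is not prescribed, such bodies exist arbitrarily close to $K\cap\{y\le0\}$ in the Hausdorff distance, for every $K$ described in the Introduction.
\end{theorem}

\begin{proof}
Apply Lemma \ref{main} in Case II, which does not use Condition 2. The deformation affects only a part of $\partial B$ contained in the fixed surface $\partial K$, whose principal curvatures are bounded below by a positive constant. For large $m$ the deformed closed surface therefore has a non-negative second fundamental form, and so it bounds a convex body. This body lies in $\{y<0\}$, because $V$ is compactly supported there. Any value of $\nu$ is reached by a dilation.
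\end{proof}

We conclude by combining the two halves of the paper.

\begin{corollary}\label{ball}
(i) The unit ball with centre at depth $H_0\in(0,1)$ is a $C^\infty$ limit of bodies which have the same waterline and support trapped modes if and only if $H_0\ge1/\sqrt2$.

(ii) For $R>0$ and any $\kappa>1$, Theorem \ref{uniq} becomes false if the cone in Condition 1 is replaced by $\{r\le R+\kappa|y|\}$, even for convex obstacles.
\end{corollary}

\begin{proof}
(i) For the ball, $\cos\alpha=H_0$ and $R=R_*\sin\alpha$. If $\alpha>\pi/4$, every sufficiently $C^1$-close body with the same waterline satisfies Condition 1. If $\alpha\le\pi/4$, a slight vertical compression towards the plane $y=0$ decreases $\alpha$ and preserves $R$ and $R_*$. The resulting spheroid satisfies Condition 2, and Theorem \ref{float} applies.

(ii) Take such a spheroid with $1<\cot\alpha<\kappa$, scaled so that its waterline has radius $R$. The convex body $K'$ of Theorem \ref{float} lies inside its tangent cone along the waterline.
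\end{proof}

\appendix
\section{Appendix}

Here we prove Theorem \ref{zero}. Constants may depend on $\delta$.

We need the following form of quantitative unique continuation, see \cite[Theorems 1.7 and 5.1]{ARRV}. Let $u$ solve a uniformly elliptic equation $\Div(\mathsf A\nabla u)+\mathsf cu=g+\Div\mathbf g$ in a bounded domain, with $\mathsf A$ symmetric and Lipschitz and $\mathsf c$ bounded. Let $\|u\|_{H^1}\le1$ and $\|g\|_{L^2}+\|\mathbf g\|_{L^2}\le\ve\le1$. Suppose that the $L^2$ norm of $u$ on a ball, or the $H^{1/2}\times H^{-1/2}$ norm of its Cauchy data on a smooth open piece of the boundary, is at most $\ve$. Then $\|u\|_{L^2}\le C\ve^c$ on compact subsets, and Caccioppoli's inequality gives the same bound in $H^1$. By even reflection in normal coordinates, the conclusion holds up to smooth parts of the boundary carrying the Neumann condition. A Robin condition is reduced to this case by dividing $u$ by a smooth positive function.

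\emph{Step 1. Duality.} For an axisymmetric $\phi\in\V$ and $t\in\mathbb R$ put
\[
\ve=\sup_{v\in\V_0,\ \|v\|_\V\le1}\Big(a(v,\phi)+t\int g_Pv\Big)+\sup_{\|b\|_{\mathcal B}\le1}\int_Sb\,\partial_s\phi .
\]
The unit ball of $\mathcal B$ is compact in $C^1$. Hence the map defined by the left sides of the equations in Theorem \ref{zero} takes the product of the unit balls of $\V_0$ and $\mathcal B$ to a weakly compact convex set. By the separation theorem, it suffices to prove that
\begin{equation}\label{obs}
|t|+\|\nabla\phi\|_{\Omega^+\cup T_2}\le e^{C\log^2m}\ve .
\end{equation}

By \eqref{trace} and \eqref{john}, the form $a(u,v)+Cm^2\int_{D\cap\{y>-d\}}uv$ is uniformly coercive on $\V_0$. Use it to represent the functional in the first supremum by an element of $\V_0$, which has norm at most $C\ve$, and subtract this element from $\phi$. We may then assume that
\begin{equation}\label{red}
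a(v,\phi)=\int(g-tg_P)v\quad(v\in\V_0),\qquad\|g\|_\Omega+\sup_{\|b\|_{\mathcal B}\le1}\int_Sb\,\partial_s\phi\le m^C\ve,
\end{equation}
where $g$ is supported in $\overline D\cap\{y\ge-d\}$.

By \eqref{vert}, $W_\phi$ satisfies $-(\Delta_x+\nu^2)W_\phi=\int ge^{\nu y}dy$ for $R_*<r<R_1$. Add to $\phi$ a function $g_1(r)e^{\nu y}$, vanishing for $r\le R_1$, so that $W_\phi$ solves this ordinary differential equation for all $r>R_*$. Every compactly supported axisymmetric test function is the sum of an element of $\V_0$ and a function $g_2(r)e^{\nu y}$ supported in $r>R_*$. So, by \eqref{vert}, $\phi$ now satisfies $-\Delta\phi=g-tg_P$ in $\Omega$ and the boundary conditions in \eqref{P}. At infinity it is the sum of a function of finite energy and a cylindrical wave. Its energy in $\{|X|<\rho\}$ is thus $O(\rho)$.

Fix a large $\rho_0$ and a small $d'>0$, and put
\begin{gather*}
G_0=\Omega\cap\{|X|<2\rho_0\},\qquad G_1=\Omega\cap\{|X-O|<4L/m\},\\
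G_2=\Omega\cap\{|X|<\rho_0,\ y<-d'\},\\
E=|t|+\|\phi\|_{H^1(G_0)},\qquad E_1=\|\phi\|_{H^1(G_1)},\qquad E_2=|t|+\|\nabla\phi\|_{G_2}.
\end{gather*}

\emph{Step 2. Multipliers.} We claim that
\begin{equation}\label{mult}
E\le m^C(E_1+E_2+\ve).
\end{equation}
For a field $Z$ tangent to $F$ and a constant $\kappa$, Maz'ya's identity (see \cite{KMV,KM}) reads
\begin{multline*}
2\int_\Omega(Z\cdot\nabla\phi+\kappa\phi)\Delta\phi=\int_\Omega\big((\Div Z-2\kappa)|\nabla\phi|^2-2DZ\nabla\phi\cdot\nabla\phi\big)\\
+\nu\int_F(2\kappa-\Div_xZ)\phi^2-\int_S(Z\cdot N)|\nabla\phi|^2 .
\end{multline*}
We use it with cut-off functions vanishing near $O$, away from which $\phi$ is locally in $H^2$.

First take $\kappa=0$ and the meridian field with components
\[
Z^r+iZ^y=-\frac z{z^2-1},\qquad z=r+iy .
\]
The integrands over $\Omega$ and $F$ on the right are then
\[
-\frac{|z|^2-1}{|z^2-1|^2}|\nabla\phi|^2\qquad\text{and}\qquad-\frac{2\nu\phi^2}{(r^2-1)^2}.
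\]
On the meridian $Z\cdot N=\sin2\alpha/(2s)+O(1)$, which is positive down to the depth $2d'$.

Multiply $Z$ by a non-negative cut-off function which vanishes for $|z|\le1$, above the flat top, for $|X-O|\le2L/m$, and on $S\cap\{y\le-2d'\}$. We can take it equal to $1$ at all points which are outside $G_1\cup G_2$ and not above the flat top. At those points $|z|^2-1\ge c/m$. The terms containing derivatives of the cut-off function are bounded by $m^C(E_1^2+E_2^2)$, and all other terms on the right are non-positive. A further cut-off at $|X|\sim\rho$ contributes $O(1/\rho)$ and disappears as $\rho\to\infty$. The left side is bounded in modulus by $m^C(\ve+|t|)E$.

Above the flat top in Case II take $Z=X$ and $\kappa=3/4$, and cut off the multiplier in $1-2/m<r<1-1/m$. The three integrands are $-|\nabla\phi|^2/2$, $-\nu\phi^2/2$ and $-(h/m)|\nabla\phi|^2$. The cut-off terms are bounded by $m^CE_1^2$. Altogether,
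\[
\|\nabla\phi\|_{G_0}^2\le m^C\big(E_1^2+E_2^2+(\ve+|t|)E\big).
\]
The Poincar\'e constant of $G_0$ is at most $m^C$, and \eqref{mult} follows.

\emph{Step 3. Propagation of smallness.} We may assume that $E=1$ and $\ve\le1$. Call a quantity \emph{small} if it is bounded by $m^C\ve^{c/\log m}$. We shall show that $E_1$ and $E_2$ are small. Then \eqref{mult} gives $1\le m^C\ve^{c/\log m}$, that is, $\ve\ge e^{-C\log^2m}$, which proves \eqref{obs}.

Take a neighbourhood of $\Gamma_1$ of size comparable to $1/m$ and a fixed neighbourhood of the arc $\delta'\le s\le\delta$, both away from $F$ and $G_P$. In each of them subtract from $\phi$ an axisymmetric solution of $-\Delta v=g$, $\partial_Nv=0$ on $S$, with $H^1$ norm at most $m^C\ve$. The difference $\phi^0$ is harmonic and satisfies the Neumann condition. By local regularity, the functions $b_i=\chi_i\partial_s\phi^0$ satisfy $\|b_i\|_{C^k}\le A_km^{k+C}$ with constants $A_k$ independent of $m$ and $\phi$. These are the constants in the definition of $\mathcal B$. Now \eqref{red} gives
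\[
\int_S\chi_i|\partial_s\phi^0|^2\le m^C\ve,\qquad i=1,2 .
\]
By interpolation, $|\partial_s\phi^0|\le m^C\ve^c$ on the middle halves of $\Gamma_1$ and $\Gamma_2$.

Since $\partial K$ is analytic, $\partial_s\phi^0$ extends holomorphically to a fixed complex neighbourhood of $[\delta',\delta]$, where it is bounded by $m^C$. In that neighbourhood, the harmonic measure of a subinterval of length $c/m$ is at least $c/\log m$ at the points of $[\delta',\delta]$. By the two-constants theorem, $\partial_s\phi^0$ is small on the whole of $[\delta',\delta]$. So the Cauchy data of $\phi^0-\mathrm{const}$ are small there. By unique continuation, $\nabla\phi$ is small in $L^2$ on $G_2$ outside any fixed neighbourhood of $\overline{G_P}$.

If $G_P$ was chosen small enough, the Cauchy--Kovalevskaya theorem gives an axisymmetric harmonic function $U_0$ near $\overline{G_P}$ with $\partial_NU_0=0$ and $\partial_sU_0(P)=1$. Test the equation for $\phi$ with $\chi U_0$, where $\chi=1$ near $\overline{G_P}$. For any constant $\bar\phi$ we get
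\[
t=\int g\chi U_0-\int\nabla\chi\cdot\big(U_0\nabla\phi-(\phi-\bar\phi)\nabla U_0\big).
\]
Hence $t$ is small. Caccioppoli's inequality then shows that $\nabla\phi$ is small near $\overline{G_P}$ as well. Thus $E_2$ is small.

To estimate $E_1$, magnify the meridian plane by $m$ about $O$. On bounded sets the geometry and the coefficients are then uniform in $m$, and norms change by factors $m^C$. Starting from $\Gamma_1$, we find that $\nabla\phi$ is small on bounded sets away from $\overline F$. The function $\phi_r$ satisfies $-\Delta\phi_r+r^{-2}\phi_r=g_r$ and, in the weak sense, the Robin condition on $F$. So it is small in $H^1$ up to $F$, away from the corner. The equation for $\phi$ then shows that $\nabla\phi_y$ is small there. Hence $\nu\phi=\phi_y$ is small on $F$, and $\phi$ itself is small in $H^1$ on bounded sets away from the corner.

In Case I, the form $a$ is coercive on functions supported in a sufficiently small fixed neighbourhood of the corner of the magnified domain. Caccioppoli's inequality therefore extends the bound to the corner. Thus $E_1$ is small, and Theorem \ref{zero} is proved.

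\end{document}
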